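\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\newcommand{\CC}{\mathbb{C}} \newcommand{\HH}{\mathbb{H}}
\newcommand{\QQ}{\mathbb{Q}} \newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}} \newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}} \newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}} \newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}} \newcommand{\cY}{\mathcal{Y}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Amp}{\overline{\operatorname{Amp}}}
\newcommand{\Mov}{\overline{\operatorname{Mov}}}
\newcommand{\Eff}{\overline{\operatorname{Eff}}}
\newcommand{\NE}{\overline{\operatorname{NE}}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ol}{\overline}

\newtheorem{Thm}{Theorem}[section]
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\newtheorem{Cor}[Thm]{Corollary}

\title[Cones of curves and of movable divisors]
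{Cones of curves and of movable divisors on moduli spaces of K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that the ample cone and the movable cone of the moduli space of
quasi-polarized K3 surfaces of degree~$2d$ are not polyhedral for any
$d\geq 9$, and that its cone of curves has uncountably many extremal rays for
all large~$d$. Both proofs use Heegner divisors that can be contracted to a
point.
\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The morphisms from a projective variety are governed by its ample cone, or
dually by its cone of curves, and its birational contractions are governed by
the cone of movable divisors. On a Mori dream space (\cite{HK}) these cones are
polyhedral, so that one can hope to list their generators. For a moduli space
the first question is whether such a list exists. We answer this question for
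the moduli space $\cF_{2d}$ of quasi-polarized K3 surfaces of large
degree~$2d$.

The space $\Pic_\RR(\cF_{2d})$ is spanned by the Noether--Lefschetz divisors,
also called Heegner divisors (\cite{BLMM}, see also \cite{LY}). Answering a
question of Peterson (\cite{Pe}), Bruinier and M\"oller proved in \cite{BM}
that their irreducible components generate a rational polyhedral cone. They
named the ample cone and the pseudo-effective cone as the next objects to be
understood. Since then, generators of the Noether--Lefschetz cone have been
computed (\cite{BBFW}), and many Heegner divisors have been shown to be
extremal in the pseudo-effective cone (\cite{BFZ}). Birational models of
$\cF_{2d}$ have been studied in low degree, where GIT descriptions are
available (\cite{Lo}, \cite{LO}). To our knowledge the shape of the ample cone,
the movable cone and the cone of curves has remained unknown in large degree.

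It turns out that the polyhedrality found in \cite{BM} fails for all three.
We write $\Amp\subseteq\Mov$ for the closed cones in $\Pic_\RR(\cF_{2d})$
generated by the ample classes and by the linear systems without fixed
component. The {\em trigonal divisor} is the irreducible Heegner divisor whose
very general member has Picard lattice
$\left(\begin{smallmatrix}2d&3\\3&0\end{smallmatrix}\right)$.

\begin{Thm}\label{thm:introMov}
For $d\geq 9$ the cones $\Amp(\cF_{2d})$ and $\Mov(\cF_{2d})$ are not
polyhedral. Neither is the closed cone generated by all prime divisors except
the trigonal divisor. No normal projective $\QQ$-factorial compactification of
$\cF_{2d}$ has a polyhedral movable cone.
\end{Thm}

Let $\NE(\cF_{2d})\subset\Pic_\RR(\cF_{2d})^\vee$ be the closed cone generated
by the complete curves. It records the Noether--Lefschetz numbers of complete
one-parameter families of K3 surfaces, and its dual is the nef cone.

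\begin{Thm}\label{thm:introNE}
For all sufficiently large~$d$ the cone $\NE(\cF_{2d})$ has a face that maps
linearly onto the round cone of positive semidefinite binary quadratic forms.
In particular it has uncountably many extremal rays, and the nef cone is not
polyhedral. Every toroidal compactification of $\cF_{2d}$ is dominated by a
projective one with the same properties.
\end{Thm}

The two theorems are not dual to each other, since Kleiman's criterion fails
on $\cF_{2d}$, see Corollary~\ref{cor:Kleiman}. We do not decide whether the
full pseudo-effective cone is polyhedral. It is obtained from the third cone in
Theorem~\ref{thm:introMov} by adding a single ray.

Both proofs start from Heegner divisors whose branches in the period domain are
disjoint. That these can be contracted is a special case of Looijenga's work
\cite{Lo}, which we reprove in Section~\ref{sec:background} in the form we
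need. In Section~\ref{sec:Mov} we find two Heegner divisors that cut out the
same divisor on the trigonal divisor, and we show that their difference is a
tangent direction of the movable cone that is not attained. The obstruction is
a quadratic form attached to a one-dimensional cusp. It goes back to Bruinier
and Freitag (\cite{BF}) and was used in \cite{HLMY} to compute the Picard group
of the Baily--Borel compactification. In Section~\ref{sec:NE} we show that one
fixed product of Shimura curves is an intersection of contractible Heegner
divisors in $\cF_{2d}$ for every large~$d$. It inherits round cones from the
classical example of the square of an elliptic curve
(\cite[Section~1.5]{La}).

The first method is not restricted to K3 surfaces. In
Theorem~\ref{thm:general} we show that for each $n\geq 7$ only finitely many
even lattices of signature $(n,2)$ give a Shimura variety with polyhedral ample
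cone or movable cone.

\section{Heegner divisors and toroidal compactifications}
\label{sec:background}

In this section we fix notation and describe Heegner divisors near the
boundary.

\medskip
\paragraph{\bf Orthogonal Shimura varieties}
Let $L$ be an even lattice of signature $(n,2)$ with $n\geq4$ that contains an
isotropic plane, and put $Q(x)=\frac12(x,x)$. Let $\cD$ be a component of
$\{z\in L_\CC : Q(z)=0,\ (z,\bar z)<0\}/\CC^\times$. We write $\Gamma_L$ for
the group of isometries of~$L$ that preserve $\cD$ and act trivially on
$L^\vee/L$, and we put $\cF_L=\Gamma_L\backslash\cD$. The Hodge bundle
$\lambda$ is normalized to be ample, so its local sections are homogeneous
functions of~$z$ of degree~$-1$. It is an interior point of $\Amp(\cF_L)$.

We fix a neat normal subgroup $\Gamma\subset\Gamma_L$ of finite index and put
$X=\Gamma\backslash\cD$. The group $\Pic(X)$ is finitely generated, since
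$\Gamma$ has finite abelianization. We identify $\QQ$-divisors on $\cF_L$ with
their pullbacks to~$X$ and to~$\cD$. A class is ample on $\cF_L$ if and only if
it is ample on~$X$.

For $x\in L^\vee$ with $Q(x)>0$ let $H_x=\cD\cap x^\perp$. Two distinct
hypersurfaces $H_x$ and $H_y$ meet if and only if $x$ and $y$ span a positive
definite plane. We put
\[
R(x)=\{x'\in x+L: Q(x')=Q(x)\},\qquad H(x)=\sum_{x'\in R(x)}H_{x'},\qquad
P_x=\bigcup_{\gamma\in\Gamma_L}H_{\gamma x}.
\]
Thus $H(x)$ is a Heegner divisor, and $P_x\leq H(x)$ is a reduced divisor
on~$X$. We will often use that
\begin{equation}\label{eq:cong}
(x',y')\equiv(x,y)\pmod{\ZZ}\qquad\text{for } x'\in R(x),\ y'\in R(y).
\end{equation}

\medskip
\paragraph{\bf The K3 lattice}
Let $\Lambda=U^{\oplus3}\oplus E_8^{\oplus2}$, of signature $(19,3)$. We fix an
isotropic basis $e,e'$ of the first copy of~$U$ with $(e,e')=-1$. For any
primitive $h\in\Lambda$ with $Q(h)=-d$ the lattice $L=h^\perp$ gives
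$\cF_L=\cF_{2d}$, and $\Gamma_L$ is the stabilizer of $h$ and $\cD$ in
$\operatorname{O}(\Lambda)$. The orthogonal projection
\[
\pi(\beta)=\beta+\frac{(\beta,h)}{2d}\,h,\qquad
(\pi\beta,\pi\beta')=(\beta,\beta')+\frac{(\beta,h)(\beta',h)}{2d},
\]
identifies $\Lambda/\ZZ h$ with $L^\vee$.

\medskip
\paragraph{\bf Toroidal compactifications}
Let $f\in L$ be primitive and isotropic. Choose an isotropic $f'\in L_\QQ$ with
$(f,f')=1$ and put $V_f=\langle f,f'\rangle^\perp$. The map
$Z\mapsto z=f'+Z-Q(Z)f$ identifies a tube domain $V_{f,\RR}+iC_f$ with~$\cD$,
where $C_f$ is a component of $\{Q<0\}$. The translations in $\Gamma$ form a
lattice $U_f\subset V_f$. A toroidal compactification $\ol X$ is given by a
collection of fans $\Sigma_f$ on the rational closures of the cones~$C_f$. We
always take this collection to be $\Gamma_L$-admissible, projective, and smooth
for~$\Gamma$. Every $\Gamma_L$-admissible collection has such a refinement. We
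use the following standard facts (\cite[Chapters~III and~IV]{AMRT}, \cite{Mu},
\cite[Chapter~9]{Pi}).
\begin{enumerate}
\item[(T1)] The variety $\ol X$ is smooth and projective. It is covered by the
images of local isomorphisms $Y_f\to\ol X$, where $Y_f$ is the interior of the
closure of $\cD/U_f$ in the toric variety of~$\Sigma_f$.
\item[(T2)] The bundle $\lambda$ extends to $\ol X$, with frame $(z,f)^{-1}$
on~$Y_f$. A power of it is the pullback of an ample bundle on the Baily--Borel
compactification, whose boundary has dimension one.
\item[(T3)] The class $a\lambda-\Theta$ is ample on $\ol X$ for some $a>0$ and
some $\Gamma_L$-invariant divisor $\Theta$ supported on the boundary.
\end{enumerate}

Suppose that finitely many Heegner divisors are given. The vectors $x\perp f$
occurring in them define hyperplanes in~$V_f$. A rational polyhedral cone in
the closure of $C_f$ meets only finitely many of these inside $C_f$ (see e.g.\
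\cite[Proposition~3.4]{MY}). After a refinement we may thus assume that each
cone of $\Sigma_f$ lies on one side of each hyperplane. We call such fans
{\em adapted}, and we always use fans that are adapted to the divisors under
consideration. A bar denotes the closure in~$\ol X$.

Let $p\in Y_f$ be a boundary point, lying in the torus orbit of the cone with
generators $\xi_1,\dots,\xi_k$. We complete these to a basis of $U_f$ and write
$Z=\sum Z_j\xi_j$. Then $e^{2\pi iZ_1},\dots,e^{2\pi iZ_k},Z_{k+1},\dots,Z_n$
are coordinates at~$p$.

\begin{Lemma}\label{le:product}
Near~$p$ each of the given Heegner divisors consists of finitely many
hypersurfaces $(z,x)=0$ with $x\perp f,\xi_1,\dots,\xi_k$. Their equations are
affine functions of $Z_{k+1},\dots,Z_n$ alone. In particular, no intersection
of their closures has a component in the boundary.
\end{Lemma}

\begin{proof}
Near~$p$ we have $Y=\im Z=Y_0+\sum_{j\leq k}t_j\xi_j$, where $Y_0$ lies in a
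fixed compact subset of $C_f$ and all $t_j>t_0$. We are free to enlarge~$t_0$.
Write $x=af'+x_0+bf$ with $x_0\in V_f$, so that $a=(x,f)\in\ZZ$.

If $a\neq0$, the equation $(z,x)=0$ reads $Q(Z-x_0/a)=Q(x)/a^2$. By its
imaginary part, $\operatorname{Re}Z-x_0/a$ is orthogonal to~$Y$ and thus has
non-negative norm. The real part then gives $|Q(Y)|\leq Q(x)$. This is
impossible for large~$t_0$, since $|Q(Y)|\geq t_0|(Y_0,\xi_1)|$.

If $a=0$, the equation is $(x_0,Z)+b=0$. It implies $(x_0,Y)=0$, which leaves
finitely many~$x_0$. For each of them no two of the numbers $(x_0,\xi_j)$ with
$j\leq k$ have opposite signs. For large $t_0$ they must therefore all vanish.
\end{proof}

\medskip
\paragraph{\bf Contractible Heegner divisors}
The use of Poincar\'e series in the next lemma is due to Looijenga (\cite{Lo}).

\begin{Lemma}\label{le:contract}
Let $v\in L^\vee$ with $0<Q(v)\leq1/4$. Then $\ol P_v$ is smooth. There are a
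morphism $\phi:\ol X\to\PP^m$, a point $o\in\PP^m$ and $k>0$ with
\[
\phi^*\cO(1)=k(\lambda+\ol P_v)\qquad\text{and}\qquad\phi^{-1}(o)=\ol P_v .
\]
In particular $\lambda+\ol P_v$ is torsion on $\ol P_v$.
\end{Lemma}

\begin{proof}
For $v',v''\in R(v)$ we have $|(v',v'')|\geq(v,v)$ by~\eqref{eq:cong}. Hence
$H_{v'}$ and $H_{v''}$ are equal or disjoint, and $\ol P_v$ is smooth by
Lemma~\ref{le:product}.

Choose an even $k>n+2$ such that $k\lambda$ is base point free on~$\ol X$, and
put
\[
\Phi(z)=\sum_{v'\in\Gamma_Lv}(z,v')^{-k}.
\]
On a compact subset of $\cD$ we have $|(z,v')|\gg\|v'\|$ for almost all~$v'$,
where $\|\cdot\|$ is a Euclidean norm. So the series converges normally and
defines a section of $k(\lambda+P_v)$ on~$X$. Consider a smooth point of the
boundary outside $\ol P_v$, with the coordinates above. Each $(z,v')$ is a
polynomial in $Z_1$ without zeros in a half-plane $\im Z_1>t_0$ that does not
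depend on~$v'$. Its absolute value is therefore non-decreasing in $\im Z_1$
there. Hence $\Phi$ is bounded near this point. By the theorems of Riemann and
Hartogs it extends to a section of $k(\lambda+\ol P_v)$.

Along the closure of the branch $H_{v'}$ this bundle has the frame
$(z,v')^{-k}$, by (T2) and Lemma~\ref{le:product}. The function
$(z,v')^k\Phi$ is constant on that branch, equal to $1$ or~$2$. So $\Phi$ has
no zero on $\ol P_v$. The sections of $k\lambda$, viewed as sections of
$k(\lambda+\ol P_v)$, have the common zero set $\ol P_v$. Together with $\Phi$
they define~$\phi$.
\end{proof}

\section{Cones of ample and movable divisors}\label{sec:Mov}

The aim of this section is a condition on~$L$ (see Theorem~\ref{thm:crit}) that
rules out polyhedrality. We detect this by a tangent cone that is not closed.

\begin{Lemma}\label{le:tangent}
Let $\cC$ be a closed convex cone in a finite-dimensional real vector space,
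let $D\in\cC$, and let $B$ and $\lambda$ be vectors. Suppose that
\begin{enumerate}
\item[i)] for every $\ve>0$ there is an $r$ with $rD+B+\ve\lambda\in\cC$,
\item[ii)] $rD+B\notin\cC$ for every positive integer~$r$.
\end{enumerate}
Then $\cC$ is not polyhedral.
\end{Lemma}

\begin{proof}
The vector $B$ lies in the closure of $\cC+\RR D$ but not in this cone. If
$\cC$ were polyhedral, then $\cC+\RR D$ would be polyhedral, hence closed.
\end{proof}

We call $v,x\in L^\vee$ a {\em good pair} if the following conditions hold.
\begin{enumerate}
\item[(a)] The vectors $v$ and $x$ span a positive definite plane, and
$Q(v)\leq1/4$.
\item[(b)] We have $|(v,y)|+2\sqrt{Q(v)Q(y)}\leq1$ for $y=x$ and for $y=x+v$.
\item[(c)] There is a primitive isotropic sublattice $J\subset L$ of rank two,
orthogonal to $v$ and~$x$, such that every $x'\in R(x)\cap J^\perp$ with
$(x',v)=(x,v)$ lies in $x+J$.
\end{enumerate}
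Given a good pair we put
\[
D=\lambda+P_v,\qquad B=H(x+v)-H(x)-b_0P_v,
\]
where the integer $b_0$ is chosen so that $B$ and $P_v$ have no common
component. We write $\ol D=\lambda+\ol P_v$, and we let $S$ be the component of
$\ol P_v$ that contains the image of~$H_v$. We also fix an ample divisor $A$
on~$\ol X$.

\begin{Lemma}\label{le:B}
Let $y\in\{x,x+v\}$. A vector $y'\in R(y)$ spans a positive definite plane with
$v$ if and only if $(y',v)=(y,v)$. The restriction of $\ol B$ to $\ol P_v$ is
zero.
\end{Lemma}

\begin{proof}
If the plane is positive definite, then $|(y',v)|<2\sqrt{Q(v)Q(y)}$. By~(b) the
integer $(y',v)-(y,v)$ is then zero. The converse follows from~(a).
Consequently $x'\mapsto x'+v$ is a bijection between the vectors with this
property in $R(x)$ and in $R(x+v)$. Since $(z,x')=(z,x'+v)$ on $H_v$, we get
$B|_{H_v}=0$. The claim follows from $\Gamma_L$-invariance and
Lemma~\ref{le:product}.
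\end{proof}

The next two propositions provide the two conditions of
Lemma~\ref{le:tangent}.

\begin{Prop}\label{prop:ample}
For every $\ve>0$ there is an $r$ such that $rD+B+\ve\lambda$ is ample on~$X$.
\end{Prop}

\begin{proof}
Choose $c>0$ such that $c\lambda-A$ is ample on~$X$, and an integer $j>c/\ve$.
By Lemma~\ref{le:B} the divisor $A'=A+j\ol B$ is ample on the fiber
$\phi^{-1}(o)$ of the morphism in Lemma~\ref{le:contract}. It is therefore
$\phi$-ample over a neighborhood of~$o$ (\cite[Theorem~1.2.17]{La}), and some
multiple $aA'$ is $\phi$-generated there. For large~$t$ the sheaf
$\phi_*\cO(aA')\otimes\cO(t)$ is globally generated. Hence $aA'+tk\ol D$ has no
base point on $\ol P_v$.

For large~$t$ the bundle $aA'+tk\lambda$ is globally generated on~$X$, so the
restriction of $aA'+tk\ol D$ to~$X$ has no base point outside $P_v$ either.
Adding $a(c\lambda-A)$ and dividing by $aj$, we find that
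$rD+B+(c/j)\lambda$ is ample on~$X$ for $r=tk/aj$.
\end{proof}

\begin{Prop}\label{prop:fixed}
For every positive integer $r$ there is a rational $\ve>0$ such that every
effective $\QQ$-divisor $G\sim_\QQ rD+B+\ve\lambda$ on~$X$ contains $S\cap X$.
\end{Prop}

\begin{proof}
We first construct elliptic curves in the boundary divisor over the cusp~$J$.
Let $f_1,f_2$ be a basis of~$J$. Choose a dual basis $f_1',f_2'$ of a rational
isotropic plane orthogonal to $v$ and~$x$. The orthogonal complement $K$ of
these four vectors is positive definite and contains $v$ and~$x$. For a
suitable sign of $f_2$, the points of $\cD$ are
\[
z=f_1'+\tau f_2'+\zeta-\sigma f_2+(\tau\sigma-Q(\zeta))f_1
\]
with $\tau\in\HH$, $\zeta\in K_\CC$ and $\im\tau\,\im\sigma>Q(\im\zeta)$. Let
$\kappa\ZZ$, with $\kappa>0$, be the group of translations of $\sigma$
contained in~$\Gamma$, and put $q=e^{2\pi i\sigma/\kappa}$. The isotropic ray
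of $-f_2$ in $\Sigma_{f_1}$ defines a boundary divisor~$\Delta$. The functions
$(\tau,\zeta,q)$ are local coordinates on $\ol X$ at each point with $q=0$, and
these points cover a dense open subset of~$\Delta$.

For $w$ in a suitable lattice $K_0\subset K\cap L$ of full rank, $\Gamma$
contains the Eichler transformations
\[
(\zeta,\sigma)\mapsto(\zeta+w,\sigma),\qquad
(\zeta,\sigma)\mapsto\bigl(\zeta+\tau w,\ \sigma+(\zeta,w)+\tau Q(w)\bigr).
\]
Hence $t\mapsto(\tau,\zeta_0+tw,0)$ defines a map
$\CC/(\ZZ+\tau\ZZ)\to\Delta$. We denote its class by~$E_w$. As $(\tau,\zeta_0)$
varies, these curves sweep out a dense subset of~$\Delta$. They meet no other
boundary divisor, and $\lambda\cdot E_w=0$ since the two transformations
fix~$f_1$. The second one multiplies $q$ by $e^{2\pi i(w,w)t/\kappa}$ times a
constant. So the sections of the conormal bundle of $\Delta$ along the curve
are theta functions of degree $(w,w)/\kappa$, that is,
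\begin{equation}\label{eq:normal}
\Delta\cdot E_w=-(w,w)/\kappa .
\end{equation}
By Lemma~\ref{le:product}, only branches $H_{y'}$ with $y'\perp J$ have
closures that meet these curves. The vectors in one coset $y'+J$ together give
the condition $(y',w)t\in\text{const}+\ZZ+\tau\ZZ$. For general $\zeta_0$ it has
$(y',w)^2$ solutions on the curve. Thus
\begin{equation}\label{eq:HE}
\ol{H(y)}\cdot E_w=\sum_{y'\in(R(y)\cap J^\perp)/J}(y',w)^2
\qquad\text{for } y\in\{v,x,x+v\}.
\end{equation}

A vector of $J^\perp$ either spans a positive definite plane with~$v$ or is a
multiple of~$v$ modulo $J_\QQ$. For $y=v$ only the second case occurs
in~\eqref{eq:HE}. For $y=x$ and $y=x+v$ the first case occurs exactly for the
coset of~$y$, by Lemma~\ref{le:B} and~(c). Since $0\leq P_v\leq H(v)$, there
is a constant $\rho$, depending on~$r$, such that
\[
(r\ol D+\ol B)\cdot E_w\;\leq\;2(x,w)(v,w)+\rho\,(v,w)^2
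\;=\;(v,w)\,(2x+\rho v,w)
\]
for all $w\in K_0$. The right hand side is a product of two independent linear
forms on~$K$. We fix a $w$ for which it is negative.

Now suppose that $G\sim_\QQ rD+B+\ve\lambda$ is effective and does not contain
$S\cap X$. There is a $\QQ$-divisor $G_\infty$ supported on the boundary with
\begin{equation}\label{eq:G}
\ol G+G_\infty\sim_\QQ r\ol D+\ol B+\ve\lambda .
\end{equation}
Let $c$ be the coefficient of $\Delta$ in $G_\infty$. We intersect with $E_w$.
From $\ol G\cdot E_w\geq0$ and~\eqref{eq:normal} we get $c\geq c_0$, where
$c_0>0$ does not depend on $G$ or~$\ve$.

On the other hand we may restrict~\eqref{eq:G} to~$S$. By
Lemmas~\ref{le:contract} and~\ref{le:B} the divisor
$G_S=(\ol G+G_\infty)|_S$ is $\QQ$-linearly equivalent to $\ve\lambda|_S$. A
multiple of it is thus the divisor of a rational section of a power
of~$\lambda$ that is regular on $S\cap X$. In the normalization of the image
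of~$S$ in the Baily--Borel compactification, the complement of $S\cap X$ has
codimension at least $n-2\geq2$. So the section extends by~(T2), and $G_S$ is
effective. The prime divisor of~$S$ given by $q=(\zeta,v)=0$ has coefficient at
least $c$ in~$G_S$. Hence
\[
c_0\;\leq\;G_S\cdot A^{n-2}\;=\;\ve\,\lambda\cdot A^{n-2}\cdot S,
\]
which is false for small~$\ve$.
\end{proof}

Let $\Eff_v(\cF_L)$ be the closed cone generated by all prime divisors on
$\cF_L$ except the image of~$H_v$. It contains $\Mov(\cF_L)$. Combining the two
propositions gives the following result.

\begin{Thm}\label{thm:crit}
If $v,x\in L^\vee$ is a good pair, then no closed convex cone $\cC$ with
$\Amp(\cF_L)\subseteq\cC\subseteq\Eff_v(\cF_L)$ is polyhedral. No normal
projective $\QQ$-factorial compactification of $\cF_L$ has a polyhedral movable
cone.
\end{Thm}

\begin{proof}
The class $D$ is semiample, so $D\in\cC$. Condition~i) of
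Lemma~\ref{le:tangent} is Proposition~\ref{prop:ample}. Suppose that
$rD+B\in\cC$. Then $rD+B+\ve\lambda$ is an interior point of $\Eff_v(\cF_L)$
for every rational $\ve>0$. It is thus represented by an effective
$\QQ$-divisor that does not contain the image of~$H_v$. This contradicts
Proposition~\ref{prop:fixed}, and condition~ii) follows.

Let $\ol\cF$ be a compactification as in the statement. Its irregularity
vanishes, so that $N^1(\ol\cF)=\Pic_\RR(\ol\cF)$. Linear systems without fixed
component on $\ol\cF$ and on $\cF_L$ correspond to each other by restriction.
If $\Mov(\ol\cF)$ were polyhedral, its image in $\Pic_\RR(\cF_L)$ would be
polyhedral, hence closed, hence equal to $\Mov(\cF_L)$.
\end{proof}

\begin{Cor}\label{cor:Kleiman}
If $L^\vee$ contains a good pair, then some class in the interior of the nef
cone of $\cF_L$ is not movable.
\end{Cor}

\begin{proof}
Choose an integer $r>0$ such that $r\lambda+B$ is ample. Then $rD+B$ has degree
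zero on the complete curves in $P_v$ and positive degree on all others. So
$rD+B+\ve\lambda$ lies in the interior of the nef cone, and
Proposition~\ref{prop:fixed} applies.
\end{proof}

\medskip
\paragraph{\bf The trigonal divisor}
For K3 surfaces a good pair is given by two isotropic classes of degrees $3$
and $\lfloor d/3\rfloor+1$ with intersection number one.

\begin{proof}[Proof of Theorem~\ref{thm:introMov}]
Write $d=3a-k$ with $k\in\{1,2,3\}$. Choose
$\ell=(\ell_1,\ell_2)\in E_8^{\oplus2}$ with $Q(\ell)=k$ and $Q(\ell_i)\leq2$.
Then $\ell$ is primitive, and
\[
h=ae+3e'+\ell
\]
is primitive with $Q(h)=-d$. We put $v=\pi(e)$ and $x=\pi(e')$. The sublattice
$\ZZ h+\ZZ e$ is primitive and $(e,h)=-3$, so the image of $H_v$ is the
trigonal divisor. By Theorem~\ref{thm:crit} it suffices to show that $v,x$ is a
good pair. We compute
\[
Q(v)=\frac9{4d},\qquad (v,x)=-\frac{d-k}{2d},\qquad
2\sqrt{Q(v)Q(x)}=\frac{d+k}{2d}.
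\]
Since $d\geq9$, this gives~(a), and it gives~(b) for $y=x$. The determinant
$4Q(v)Q(y)-(v,y)^2$ is the same for $y=x$ and for $y=x+v$. Moreover
\[
|(v,x+v)|=\frac{|9-(d-k)|}{2d}\leq|(v,x)|,
\]
because $d-k\geq6$. Hence (b) holds for $y=x+v$ as well.

For~(c) we take $J$ inside the last two copies of~$U$. Let $x'$ be as in~(c).
Then $x'-x\in L$ is orthogonal to $J$ and to~$e$. Modulo $J$ it is therefore of
the form $ce+w$ with $c\in\ZZ$ and $w=(w_1,w_2)\in E_8^{\oplus2}$.
Orthogonality to~$h$ means $3c=(w,\ell)$, and $Q(x')=Q(x)$ means $c=Q(w)$. If
$w_i\neq0$, then
\[
(w_i,\ell_i)\leq2\sqrt{2\,Q(w_i)}<3\,Q(w_i).
\]
It follows that $w=0$ and $c=0$.
\end{proof}

\section{Cones of complete curves}\label{sec:NE}

We now prove Theorem~\ref{thm:introNE}. The face will be cut out by means of
the following observation.

\begin{Lemma}\label{le:face}
Let $\cC$ be the closed convex cone generated by vectors $(\gamma_i)_{i\in I}$
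in a finite-dimensional real vector space, and let $\cC_0$ be the closed
subcone generated by those with $i\in I_0\subset I$. Let $A$ and $F$ be linear
forms such that
\begin{enumerate}
\item[i)] $A$ is positive on $\cC\setminus\{0\}$,
\item[ii)] $F(\gamma_i)=0$ for $i\in I_0$ and $F(\gamma_i)\geq A(\gamma_i)$ for
$i\notin I_0$.
\end{enumerate}
Then $\cC_0$ is a face of~$\cC$. If a linear map sends $\cC_0$ onto a cone
$\cC'$, then every extremal ray of $\cC'$ is the image of an extremal ray
of~$\cC$.
\end{Lemma}

\begin{proof}
Clearly $F\geq0$ on~$\cC$. Write $\gamma\in\cC\cap\ker F$ as a limit of sums
$\alpha_j+\beta_j$, where $\alpha_j$ and $\beta_j$ are non-negative
combinations of the generators indexed by $I_0$ and by its complement. Then
$A(\beta_j)\leq F(\beta_j)\to0$, so $\beta_j\to0$ and $\gamma\in\cC_0$. The
preimage in $\cC_0$ of an extremal ray of $\cC'$ is a face of~$\cC$. It is
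generated by its extremal rays, and one of them has non-zero image.
\end{proof}

\medskip
\paragraph{\bf A product of Shimura curves}
We refer to \cite{Vo} for the facts on quaternion orders that follow. Let
$T=\cO_0\cap\cO_1$ be an Eichler order of level~$2$ in the indefinite
quaternion algebra over $\QQ$ of discriminant~$15$, where the $\cO_i$ are
maximal orders. With the reduced norm as quadratic form, $T$ is an even lattice
of signature $(2,2)$ with $T^\vee/T\cong(\ZZ/30)^2$. It contains a unit of
norm~$-1$. It also contains an Atkin--Lehner element $\varpi$ of norm~$2$,
which satisfies $\cO_1=\varpi^{-1}\cO_0\varpi$ and $\varpi^2\in2T^\times$. The
domain $\cD_T$ of~$T$ is $\HH\times\HH$, and $H_y$ is the graph of the M\"obius
transformation~$y$.

A superscript~$1$ denotes units of norm one. We fix a torsion-free subgroup
$\Gamma_1\subset T^1$ of finite index that acts trivially on $T^\vee/T$ from
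both sides. Then $C=\Gamma_1\backslash\HH$ is a compact curve, and we put
$W=C\times C$.

\begin{Prop}\label{prop:round}
There are nef classes $\eta_s$ on~$W$, depending quadratically on $s\in\RR^2$,
that lie in the span of $\lambda$ and of the Heegner divisors of the
lattice~$T$, and such that $\eta_s\cdot\eta_t=c\,\det(s,t)^2$ with a constant
$c>0$.
\end{Prop}

\begin{proof}
The Shimura curve $E=\cO_0^1\backslash\HH$ has genus one. Let $\omega$ be a
holomorphic one-form on~$E$ with $\int_Ei\,\omega\wedge\bar\omega=1$. Let
$\alpha_j:C\to E$ be induced by $\varpi^j$ for $j=0,1$, and put
$\omega_j=\alpha_j^*\omega$. These two forms are linearly independent.
Otherwise the pullback of $\omega$ to $\HH$ would be invariant under $\cO_0^1$
and $\cO_1^1$. By strong approximation these groups generate $\cO_0[1/2]^1$
(\cite[Section~II.1.4]{Se}), which is dense in $\operatorname{SL}_2(\RR)$.

For $s=(s_0,s_1)$ we put $\omega_s=s_0\omega_0+s_1\omega_1$ and
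\[
\theta_s=\operatorname{pr}_1^*\omega_s-\operatorname{pr}_2^*\omega_s,\qquad
\eta_s=[\,i\,\theta_s\wedge\bar\theta_s\,]\in H^2(W,\RR).
\]
These classes are represented by semi-positive forms. By the independence just
shown, $\theta_s\wedge\theta_t$ is $\det(s,t)$ times a fixed non-zero
holomorphic two-form. This gives the intersection numbers.

Let $Z_{jk}$ be the pullback of the diagonal of $E\times E$ under
$\alpha_j\times\alpha_k$. Its class is $[i\,\theta\wedge\bar\theta]$ with
$\theta=\operatorname{pr}_1^*\omega_j-\operatorname{pr}_2^*\omega_k$. Hence
$\eta_s-\sum s_js_k[Z_{jk}]$ has no K\"unneth component in
$H^1(C)\otimes H^1(C)$. It is also invariant under exchanging the factors, so
it is a multiple of $\lambda=\frac12K_W$. It remains to express $Z_{00}$,
$Z_{11}$ and $Z_{01}+Z_{10}$ by Heegner divisors.

For a lattice $T\subseteq T'\subseteq T^\vee$ let $H(T',m)$ be the sum of the
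$H_y$ over all $y\in T'$ of norm~$m$. This is a finite sum of Heegner divisors
of~$T$. By definition $2Z_{jj}=H(\cO_j,1)$, while $2Z_{10}$ and $2Z_{01}$ are
the sums of the $H_y$ over the vectors of norm~$2$ in $\cO_0\varpi$ and in
$\varpi\cO_0$. At the prime~$2$ the order $T$ consists of the matrices
$\left(\begin{smallmatrix}a_1&a_2\\2a_3&a_4\end{smallmatrix}\right)$, and these
two sublattices of~$T$ are given by $2\mid a_1$ and by $2\mid a_4$. Their union
thus contains all vectors of norm~$2$ in~$T$. Their intersection is
$T\varpi=2T\varpi^{-1}$, and $T\subset T\varpi^{-1}\subset T^\vee$. We conclude
that
\[
2(Z_{01}+Z_{10})=H(T,2)+H(T\varpi^{-1},1/2). \qedhere
\]
\end{proof}

Let $\cY\subset T^\vee$ be a finite set of vectors representing the Heegner
divisors used in this proof. They all have norm at most~$2$.

\medskip
\paragraph{\bf The choice of the polarization}
We use two results of Nikulin on an even lattice $M$ whose signature is
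componentwise at most that of an indefinite even unimodular lattice
(\cite[Corollary~1.12.3 and Theorem~1.14.4]{Ni}). If the difference of the
ranks exceeds the number $g$ of generators of $M^\vee/M$, then $M$ embeds
primitively. If this difference is at least $g+2$ and the complement is
indefinite, then any two primitive embeddings differ by an isometry of the
unimodular lattice.

By the first result we can embed $T$ primitively into the summand
$U^{\oplus2}\oplus E_8^{\oplus2}$ of $\Lambda$ orthogonal to $e$ and~$e'$. Its
orthogonal complement in $\Lambda$ is $M=U\oplus M_0$, where $M_0$ is positive
definite of rank~$16$. The second result applies to~$M$.

\begin{Lemma}\label{le:h}
Let $\mu>0$. For all large~$d$ there is a primitive $h\in M$ with $Q(h)=-d$
such that every non-zero $u\in M^\vee\cap h^\perp$ has $Q(u)>\mu$.
\end{Lemma}

\begin{proof}
There are finitely many $w\in M_0^\vee$ with $0<Q(w)\leq\mu$. For a large
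prime~$p$ each of them defines a hyperplane in $M_0/pM_0$. Each affine quadric
$Q=\text{const}$ in this space has at least $p^{15}-p^8$ points, and at most
$2p^{14}$ of them lie on a given hyperplane. We can therefore fix $p$ such that
for every~$d$ there is an $\ell\in M_0\setminus pM_0$ with $Q(\ell)\equiv-d$
and $(\ell,w)\not\equiv0$ modulo~$p$ for all these~$w$. The vector
$h=ae+pe'+\ell$ with $ap=d+Q(\ell)$ is primitive and has $Q(h)=-d$.

If $u=\alpha e+\beta e'+w\in M^\vee$ is orthogonal to~$h$, then
$\alpha p+\beta a=(\ell,w)$, and therefore
\[
Q(u)=Q(w-\beta\ell/p)+\beta^2d/p^2 .
\]
Suppose that $d>\mu p^2$ and $Q(u)\leq\mu$. Then $\beta=0$, so $p$ divides
$(\ell,w)$ and $Q(w)\leq\mu$. This forces $w=0$ and then $\alpha=0$.
\end{proof}

For such an~$h$ let $L=h^\perp\subset\Lambda$ and
$N=\pi(M)=L^\vee\cap T^\perp$. The lattice $N$ is positive definite of
rank~$17$, and its dual is $M^\vee\cap h^\perp$. By Mahler's transference
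theorem (\cite[Chapter~VIII]{Ca}) it has a basis of vectors of norm at most
$c_1/\mu$, with an absolute constant~$c_1$. We fix $\mu>12$ so large that we
obtain a basis $u_1,\dots,u_{17}$ with $Q(u_i)\leq10^{-4}$, and we assume from
now on that $d$ is large enough for Lemma~\ref{le:h}.

Let $\cV$ be the set of primitive vectors $\sum a_iu_i\in N$ with all
$|a_i|\leq2$. They are primitive in $L^\vee$ and have norm at most~$1/8$. For
$p\in\{2,3,5\}$ every line in $N/pN$ is spanned by an element of~$\cV$. The
action of $\Gamma_1\times\Gamma_1$ on~$T$ extends to $\Lambda$ by the identity
on~$M$. Hence the inclusion $\cD_T\subset\cD$ induces a morphism
$\iota:W\to\cF_{2d}$.

\begin{Prop}\label{prop:W}
The intersection of the divisors $P_v$ for $v\in\cV$ in $\cF_{2d}$ is
$\iota(W)$. For every $y\in\cY$ the Heegner divisor of~$y$ on~$W$ is the
pullback of a Heegner divisor on $\cF_{2d}$.
\end{Prop}

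\begin{proof}
Clearly $\iota(W)$ lies in each $P_v$. Conversely, let $z\in\cD$ and suppose
that for each $v\in\cV$ there is a $v'\in\Gamma_Lv$ orthogonal to~$z$. These
vectors lie in a positive definite space. For $u,v\in\cV$ the numbers $(u,v)$
and $(u',v')$ thus have absolute value at most $1/4$, and they are equal
by~\eqref{eq:cong}. So $v\mapsto v'$ extends to an isometric embedding
$j:N\to L^\vee$ with $j(u)\equiv u$ modulo~$L$. We extend it to $M_\QQ$ by
$j(h)=h$. For $\beta\in M$ we have
$j(\beta)-\beta=j(\pi\beta)-\pi\beta\in L$, and hence $j(M)\subset\Lambda$.

Suppose that $j(M)$ is not primitive. Then $j(\beta)\in p\Lambda$ for some
prime~$p$ and some $\beta\in M\setminus pM$. Here $p$ divides
$|M^\vee/M|=900$. Since $h$ is primitive, $\beta$ does not lie in
$\ZZ h+pM$. So $\pi\beta$ spans a line in $N/pN$, which is also spanned by some
$v\in\cV$. It follows that $v'=j(v)\in pL^\vee$, although $v'$ is primitive.

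Hence $j(M)$ is primitive, and $j$ is the restriction of some
$\gamma\in\operatorname{O}(\Lambda)$. The reflection in a vector of~$T$ of
norm~$-1$ fixes $M$ and exchanges $\cD$ with its complex conjugate. After
composing with it if necessary we have $\gamma\in\Gamma_L$. Now
$\gamma^{-1}z\in\cD_T$, which proves the first claim.

The projection $L^\vee\to T^\vee$ is surjective with kernel~$N$. So $y\in\cY$
lifts to a vector $x=y+u\in L^\vee$ with $u\in N_\QQ$ and $Q(u)\leq1$. Let
$x'=y'+u'\in R(x)$ be such that $H_{x'}$ meets $\cD_T$. Then $Q(y')\geq0$, so
$Q(u')\leq Q(x)\leq3$ and $Q(u'-u)\leq12$. Since $x'-x\in L$, the vector $u'-u$
lies in $N^\vee$, and it is zero by the choice of~$\mu$. The vectors $x'$ in
question are therefore exactly the sums $y'+u$ with $y'\in y+T$ and
$Q(y')=Q(y)$. This says that $H(x)$ restricts to the Heegner divisor of~$y$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:introNE}]
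Put $F=\sum_{v\in\cV}(\lambda+P_v)$. By Lemma~\ref{le:contract} the class
$\lambda+P_v$ has degree zero on the complete curves in~$P_v$. On every other
irreducible complete curve its degree is at least that of~$\lambda$. By
Proposition~\ref{prop:W} we can apply Lemma~\ref{le:face} with $A=\lambda$.
The closure $\cC_0$ of $\iota_*\NE(W)$ is thus a face of $\NE(\cF_{2d})$.

By Propositions~\ref{prop:round} and~\ref{prop:W} there are classes
$\tilde\eta_s\in\Pic_\RR(\cF_{2d})$, quadratic in~$s$, with
$\iota^*\tilde\eta_s\equiv\eta_s$. Consider the linear map that sends a curve
class $\gamma$ to the binary quadratic form $s\mapsto\tilde\eta_s\cdot\gamma$.
It maps $\cC_0$ into the positive semidefinite forms, because the $\eta_s$ are
nef. Nef classes on the surface $W$ lie in $\NE(W)$, and $\iota_*\eta_t$ is
mapped to $c\,\det(s,t)^2$. So the image of $\cC_0$ is the whole cone of
positive semidefinite forms. By Lemma~\ref{le:face} each of its uncountably
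many extremal rays lifts to an extremal ray of $\NE(\cF_{2d})$.

Finally, we refine the fans of a given toroidal compactification so that they
are as in Section~\ref{sec:background} and adapted to the $H(v)$ for $v\in\cV$.
The quotient $\ol\cF$ of $\ol X$ by $\Gamma_L/\Gamma$ is a projective
$\QQ$-factorial toroidal compactification of $\cF_{2d}$. Since $W$ is compact,
Lemma~\ref{le:product} shows that the intersection of the $\ol P_v$ in
$\ol\cF$ is still $\iota(W)$. With the notation of~(T3) and
$\ol F=\sum_{v\in\cV}(\lambda+\ol P_v)$, Lemma~\ref{le:face} now applies to the
linear forms $a\lambda-\Theta$ and $a\ol F-\Theta$. The rest of the argument is
unchanged.
\end{proof}

\section{The case of arbitrary lattices}\label{sec:general}

Good pairs exist as soon as the discriminant is large. No hyperbolic plane
needs to split off over~$\ZZ$.

\begin{Thm}\label{thm:general}
Let $n\geq7$. For all but finitely many even lattices $L$ of signature $(n,2)$
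the cones $\Amp(\cF_L)$ and $\Mov(\cF_L)$ are not polyhedral, and no normal
projective $\QQ$-factorial compactification of $\cF_L$ has a polyhedral movable
cone.
\end{Thm}

\begin{proof}
There are finitely many even lattices of given rank and discriminant. We may
thus assume that $\delta=|\det L^\vee|$ is small in terms of~$n$, and we have
to find a good pair. We use Blaney's theorem (\cite{Bl}) that an indefinite
quadratic form on a lattice of rank~$r$ takes a positive value at most
$c_r|\det|^{1/r}$, where $c_r$ depends only on~$r$. We also use Meyer's theorem
that an indefinite rational form of rank at least five is isotropic.

By Blaney's theorem there is a primitive $v_0\in L^\vee$ with
$0<Q(v_0)\leq1/64$. The projection of $L^\vee$ to $v_0^\perp$ contains a
primitive isotropic vector~$y_0$. Its lifts $y_0+tv_0$, where $t$ runs through
a coset of~$\ZZ$, are primitive in $L^\vee$ and have norm $t^2Q(v_0)$. One of
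these lifts, say~$v$, satisfies $1/64\leq Q(v)\leq1/16$.

The projection of $L^\vee$ to $v^\perp$ has determinant at most $32\delta$ in
absolute value. So it contains a vector $y$ with $0<Q(y)\leq1/16$. We choose a
lift $x=y+tv\in L^\vee$ with $-1\leq t\leq0$. Then $v$ and $x$ span a positive
definite plane, and $v$, $x$ and $x+v$ have norm at most $1/8$. This gives~(a)
and~(b).

The orthogonal complement of this plane has signature $(n-2,2)$. Applying
Meyer's theorem twice, we find in it a primitive isotropic sublattice
$J\subset L$ of rank two. The form $Q$ is positive semidefinite on $J^\perp$
with radical~$J_\QQ$. For $x'\in R(x)\cap J^\perp$ the integer $Q(x'-x)$ lies
between $0$ and $4Q(x)\leq1/2$. Hence $x'-x\in J$, which proves~(c).
Theorem~\ref{thm:crit} now gives the claim.
\end{proof}

\end{document}
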